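\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\RE}{Re}

\title[Moments in Gauss's mean value formulas and the sphere problem]{On the third and fourth moments of the error terms in Gauss's mean value formulas and in the sphere problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Combining a majorant inequality with Poisson summation and the spacing theorem of Robert and Sargos, we prove that the conjectured error terms $O(N^{1/2+\eps})$ in Gauss's mean value formulas for class numbers and $O(R^{1+\eps})$ in the sphere problem hold in fourth-power mean. The bounds are unconditional and their exponents are best possible. The second holds for every rational ellipsoid, uniformly in the centre. We also obtain an asymptotic formula, with a power saving, for the third moment in the sphere problem.
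\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Gauss's mean value formulas}
Let $D\equiv0,1\pmod4$ be a non-square integer. We write $h(D)$ for the number of proper equivalence classes of primitive binary quadratic forms of discriminant $D$, counting only positive definite forms if $D<0$. If $D>0$, the unit $\varepsilon_D=(t+u\sqrt D)/2$ comes from the smallest positive solution of $t^2-Du^2=4$. All other integers $D$ contribute zero to our sums. With $C=\log2\pi-\zeta'(2)/\zeta(2)-1$, define $E_1,\dots,E_4$ for real $x\ge1$ by
\begin{align*}
\sum_{n\le x}h(-4n)&=\frac{4\pi}{21\zeta(3)}x^{3/2}-\frac2{\pi^2}x+E_1(x),\\
\sum_{n\le x}h(-n)&=\frac{\pi}{18\zeta(3)}x^{3/2}-\frac3{2\pi^2}x+E_2(x),\\
\sum_{n\le x}h(n)\log\varepsilon_n&=\frac{\pi^2}{18\zeta(3)}x^{3/2}-\frac3{\pi^2}(C+\log x)x+E_3(x),\\
\sum_{n\le x}h(4n)\log\varepsilon_{4n}&=\frac{4\pi^2}{21\zeta(3)}x^{3/2}-\frac4{\pi^2}\Big(C+\frac83\log2+\log x\Big)x+E_4(x).
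\end{align*}
These averages go back to Articles 302 and 304 of the \emph{Disquisitiones} \cite{Ga}. For positive discriminants the leading term was proved by Siegel \cite{Si} and the next one by Shintani \cite{Sh}. The bound $E_j(x)\ll x^{21/32+\eps}$ is due to Chamizo and Iwaniec \cite{CI2} for $j=1,2$ and to Chamizo and Ubis \cite{CU} for $j=3,4$. Jia, Luo, Song and Xiong \cite{JLSX} recently lowered the exponent to $55/84$, and to $118/181$ under the Generalized Riemann Hypothesis. One expects that $E_j(x)\ll x^{1/2+\eps}$.

The companion question concerns
\[
P(r)=\#\{\mathbf x\in\Z^3:|\mathbf x|\le r\}-\tfrac43\pi r^3 ,
\]
for which the conjecture is $P(r)\ll r^{1+\eps}$. After Chamizo and Iwaniec \cite{CI1} and Heath-Brown \cite{HB99}, Bellotti and Kerr \cite{BK} reached the exponent $55/42$. In mean square the conjecture has been known since 1940, when Jarn\'ik \cite{Ja} proved that
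\begin{equation}\label{eq:jarnik}
\int_0^RP(r)^2\,dr\sim cR^3\log R,\qquad c>0;
\end{equation}
see \cite{La,HKLW} for refinements. In the plane, moments up to the ninth are known to have the expected order \cite{Ts,HB92}. In three dimensions we know of no such result for any moment above the second, unless one also averages over the centre of the ball, as in \cite{CGG}. In this paper we prove both conjectures for all moments up to the fourth.

\subsection{Main results}

\begin{theorem}\label{thm:class}
For $j=1,2,3,4$ and every $\eps>0$,
\[
\int_1^X|E_j(x)|^4\,dx\ll_\eps X^{3+\eps}.
\]
\end{theorem}

For a positive definite symmetric $3\times3$ matrix $\mathsf A$ and $\xi\in\mathbb R^3$ put
\[
P_{\mathsf A,\xi}(r)=\#\{\mathbf x\in\Z^3:(\mathbf x-\xi)^T\mathsf A(\mathbf x-\xi)\le r^2\}-\frac{4\pi r^3}{3\sqrt{\det\mathsf A}}.
\]

\begin{theorem}\label{thm:sphere}
If $\mathsf A$ has rational entries, then, uniformly in $\xi\in\mathbb R^3$ and $R\ge1$,
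\[
\int_0^R|P_{\mathsf A,\xi}(r)|^4\,dr\ll_{\mathsf A,\eps}R^{5+\eps}.
\]
In particular this holds for $P(r)$.
\end{theorem}

Neither exponent can be lowered. For $P$ this follows from \eqref{eq:jarnik}. For $E_j$ it follows because $|E_j'(x)|\asymp\sqrt x$ between consecutive large integers.

\begin{corollary}\label{cor:exc}
If $0<\eta\le\frac14$, then $|E_j(N)|\le N^{1/2+\eta}$ for all but $O(X^{1-4\eta+\eps})$ integers $N\le X$. If $\eta>\frac14$, then $|P(r)|\le r^{1+\eta}$ for all $r$ outside a set of finite Lebesgue measure.
\end{corollary}

Theorem~\ref{thm:sphere} also makes it possible to evaluate the third moment. Let $r_3(n)$ count the representations of $n$ as a sum of three squares, and for a rational number $k/q$ put $\g(k/q)=\big(q^{-1}\sum_{x\bmod q}e(kx^2/q)\big)^3$. Define
\[
\Sigma_1=\sum_{\sqrt{n_1}+\sqrt{n_2}=\sqrt{n_3}}\frac{r_3(n_1)r_3(n_2)r_3(n_3)}{n_1n_2n_3},\qquad
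\Sigma_2=\sum_{\alpha_1^{-1}+\alpha_2^{-1}=\alpha_3^{-1}}\frac{\g(\alpha_1)\g(\alpha_2)\overline{\g(\alpha_3)}}{\sqrt{\alpha_1\alpha_2\alpha_3}},
\]
where the $n_i$ are positive integers and the $\alpha_i$ are positive rationals.

\begin{theorem}\label{thm:third}
Both series converge absolutely, and for $R\ge1$,
\[
\int_0^RP(r)^3\,dr=-\Big(\frac{3}{16\pi^3}\Sigma_1+3\sqrt2\,\RE\big(e(-\tfrac18)\Sigma_2\big)\Big)R^4+O\big(R^{4-1/800}\big).
\]
\end{theorem}

The series $\Sigma_1$ is the analogue of Tsang's constant for the circle \cite{Ts}. The series $\Sigma_2$ has no counterpart there: it comes from the highest frequencies of $P$, that is, from its jumps. We do not determine whether the total constant is nonzero.

\begin{remark}
We do not improve the pointwise exponents, and the pointwise conjectures remain open. A proof of the Generalized Riemann Hypothesis has been announced (see \cite{Liu}); nothing below uses it, or any zero-free region.
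\end{remark}

\subsection{Relation with earlier estimates}
A pointwise bound $P(r)\ll r^{1+\theta}$ and \eqref{eq:jarnik} give only $R^{5+2\theta+\eps}$ for the fourth moment. Even the value $\theta=\frac14$, which is recorded in \cite{BK} as a consequence of the Generalized Riemann Hypothesis, leaves a loss of $R^{1/2}$.

The method used in the plane also falls short. For $r\asymp R$, the function $P(r)/r$ is essentially a sum of the dyadic blocks
\begin{equation}\label{eq:block}
\sum_{n\asymp N}\frac{r_3(n)}ne(r\sqrt n),\qquad N\le R^2 .
\end{equation}
In the planar problem the blocks decay with $N$, but here they all have mean square of order $1$. The theorem of Robert and Sargos \cite{RS}, applied as in \cite{IS}, bounds the fourth moment of \eqref{eq:block} by $R^\eps(1+N^{3/2}/R)$. This is adequate only for $N\le R^{2/3}$. Our contribution is the bound $R^\eps$ in the whole range.

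\subsection{Outline of the proof}
The summation formulas of Section~\ref{sec:prelim} reduce every case to blocks like \eqref{eq:block}. Put $L=R/\sqrt N$. In Section~\ref{sec:char} we split the normalized coefficients into a part made of functions of period $O(K)$ and a remainder which is $O(N^\eps)$ and has mean square about $1/K$. In Section~\ref{sec:exp}, Poisson summation turns the first part into sums of length $O(KL)$, whose fourth moment is admissible if $K^2L\le N$. For the remainder we prove an inequality (Lemma~\ref{lem:rough}) that is admissible if $K^2L\ge N$. The two conditions meet exactly, and no power of $R$ is lost. Section~\ref{sec:transfer} deduces Theorems~\ref{thm:class} and~\ref{thm:sphere}. In Section~\ref{sec:third} the fourth moment allows us to discard all but very small periods, after which the third moment can be computed.

The idea of treating class numbers both as values $L(1,\chi)$ and through exponential sums is that of \cite{CI1}. Lemma~\ref{lem:rough} rests on the majorant principle \cite[Chapter 7]{Mo}, used in the spirit of Heath-Brown's estimate for double zeta sums \cite{HB79}.

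\subsection{Notation}
As usual $e(x)=e^{2\pi ix}$, $\hat f(y)=\int f(x)e(-xy)\,dx$, and $\chi_D$ is the Kronecker symbol. The denominator of a rational number $\alpha$ is $\den\alpha$. The value of $\eps>0$ may change from line to line. We put
\[
\|F\|_{p,R}=\Big(\frac1R\int_R^{2R}|F(t)|^p\,dt\Big)^{1/p}.
\]
Fix a smooth even function $W$ with $0\le W\le1$, equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$, and put $w(y)=W(y)-W(2y)$ for $y>0$. Then $\sum_Nw(n/N)=1$ for $n\ge1$, where $N=1,2,4,\dots$. A \emph{weight} is a smooth function $v$ supported in $[\frac14,4]$; implied constants may depend on bounds for its derivatives. For a sequence $a$ we write
\[
Z(t;a,N,v)=\sum_{n\ge1}\frac{a(n)}{\sqrt n}\,v\Big(\frac nN\Big)e(t\sqrt n).
\]

\section{Class numbers and summation formulas}\label{sec:prelim}

This section recalls the class number identities we need and gives the summation formulas, first for class numbers and then for ellipsoids.

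\subsection{Class numbers}
As in \cite{CU,JLSX}, let
\begin{equation}\label{eq:Lform}
N_+(n)=\sqrt n\sum_{d^2\mid n}\frac{L(1,\chi_{n/d^2})}d,\qquad
N_-(n)=\frac{\sqrt n}\pi\sum_{d^2\mid n}\frac{L(1,\chi_{-n/d^2})}d,
\end{equation}
where only those $d$ occur for which $\pm n/d^2$ is a non-square discriminant. Thus $N_\pm(n)\ll n^{1/2+\eps}$. The number $N_-(n)$ is the Hurwitz class number, and by Gauss's theorem
\begin{equation}\label{eq:r3}
r_3(n)=12\big(N_-(4n)-2N_-(n)\big).
\end{equation}
Dirichlet's formula and M\"obius inversion give \cite[Lemma 2.1]{JLSX}
\begin{equation}\label{eq:mobius}
\begin{aligned}
h(n)\log\varepsilon_n&=\sum_{k^2\mid n}\mu(k)N_+(n/k^2),\\
h(4n)\log\varepsilon_{4n}&=\sum_{k^2\mid n,\ k\text{ odd}}\mu(k)\big(N_+(4n/k^2)-N_+(n/k^2)\big).
\end{aligned}
\end{equation}
With $N_-$ on the right, the same formulas give $h(-n)$ and $h(-4n)$, except at the discriminants $-3$ and $-4$.

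\subsection{Shintani's summation formulas}
Let $C_0=\log2\pi+\zeta'(2)/\zeta(2)-1$, and define $\Delta_1^\pm,\Delta_4^\pm$ by
\begin{align*}
\sum_{n\le x}N_+(n)&=\frac{\pi^2}{18}x^{3/2}-\frac x2(\log x+C_0)+\Delta_1^+(x),\\
\sum_{n\le x}N_+(4n)&=\frac{2\pi^2}9x^{3/2}-x\Big(\log x+C_0+\frac53\log2\Big)+\Delta_4^+(x),\\
\sum_{n\le x}N_-(n)&=\frac\pi{18}x^{3/2}-\frac x4+\Delta_1^-(x),\\
\sum_{n\le x}N_-(4n)&=\frac{2\pi}9x^{3/2}-\frac x2+\Delta_4^-(x).
\end{align*}
Fix smooth monotone functions $\rho,\kappa$ with $\rho=1$ on $(-\infty,0]$, $\rho=0$ on $[1,\infty)$, $\kappa=0$ on $[0,\frac14]$ and $\kappa=1$ on $[\frac12,\infty)$. For $16\le R\le r\le2R$ put $g(t)=t\kappa(t)\rho(R(t-r))$ and
\[
T_+(y)=\int_0^\infty g(t)\cos(2\pi yt)\,dt,\qquad T_-(y)=-\int_0^\infty g(t)\sin(2\pi yt)\,dt .
\]

\begin{lemma}\label{lem:shintani}
We have
\begin{align*}
\Delta_1^\pm(r^2)&=\sum_{n\ge1}\frac{N_\pm(4n)}{\sqrt n}T_\pm(\sqrt n)+O(R^{1+\eps}),\\
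\Delta_4^\pm(r^2/4)&=\sum_{n\ge1}\frac{N_\pm(n)}{\sqrt n}T_\pm(\sqrt n/2)+O(R^{1+\eps}).
\end{align*}
For $y\ge\frac12$ and every integer $A\ge0$ we have $T_\pm(y)\ll_A(R/y)^{A+1}$, and
\begin{equation}\label{eq:T}
T_\pm(y)=-\frac1{2\pi y}\int_0^1\rho'(s)\Big(r+\frac sR\Big)\tau_\pm\Big(2\pi y\Big(r+\frac sR\Big)\Big)ds+O(y^{-2}),
\end{equation}
where $\tau_+=\sin$ and $\tau_-=\cos$.
\end{lemma}

\begin{proof}
The first two formulas are Shintani's summation formulas, in the form of \cite[Propositions 2.3, 2.4]{CU} and \cite[Lemmas 2.4, 2.5]{JLSX}, applied to $g$. This is the weight of \cite{JLSX}, with smoothing width $1/R$. It is shown in \cite[Proofs of Propositions 6.2 and 7.1]{JLSX} that all terms other than the displayed dual sums add up to the stated main terms, with error $O(R^{1+\eps})$; the integrals over $[r,r+1/R]$ that occur there are $O(R)$. Removing the smoothing affects $O(1)$ terms, each $O(R^{1+\eps})$.

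The bound for $T_\pm$ follows from $\|g^{(A+1)}\|_1\ll R^{A+1}$. For \eqref{eq:T}, integrate by parts once, and note that $(t\kappa(t))'\rho(R(t-r))$ has total variation $O(1)$.
\end{proof}

\subsection{Rational ellipsoids}
Let $\mathsf A$ be rational. Dividing $\mathsf A$ by a positive integer only rescales $r$, so we may assume that $Q(\mathbf m)=\mathbf m^T\mathsf A^{-1}\mathbf m$ is integer-valued on $\Z^3$. Put
\[
r_{Q,\xi}(n)=\sum_{Q(\mathbf m)=n}e(\mathbf m\cdot\xi).
\]
This is real, and $r_{Q,\xi}(n)\ll n^{1/2+\eps}$: fix one variable, complete the square, and use the divisor bound for a definite binary form.

\begin{lemma}\label{lem:poisson}
Let $\phi$ be an even Schwartz function with $\int\phi=1$ and $\hat\phi$ compactly supported. Extend $P_{\mathsf A,\xi}$ to an odd function, and for $0<H\le\frac12$ let $\tilde P(r)=\int\phi(s)P_{\mathsf A,\xi}(r-Hs)\,ds$. Then, uniformly in $r>0$ and $\xi$,
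\[
\tilde P(r)=-\frac r{\pi\sqrt{\det\mathsf A}}\sum_{n\ge1}\frac{r_{Q,\xi}(n)}n\hat\phi(H\sqrt n)\cos(2\pi r\sqrt n)+O\Big(\log\frac1H\Big).
\]
\end{lemma}

\begin{proof}
If $Q(\mathbf m)=n\ge1$, the Fourier transform of the ellipsoid $\mathbf x^T\mathsf A\mathbf x\le r^2$ at $\mathbf m$ is $(\det\mathsf A)^{-1/2}\beta_n(r)$, where
\[
\beta_n(r)=\frac{\sin(2\pi r\sqrt n)}{2\pi^2n^{3/2}}-\frac{r\cos(2\pi r\sqrt n)}{\pi n}
\]
is odd in $r$. The function $\int\phi(s)\operatorname{sgn}(r-Hs)\mathbf 1[\mathbf x^T\mathsf A\mathbf x\le(r-Hs)^2]\,ds$ is continuous and rapidly decreasing in $\mathbf x$, and its Fourier transform has compact support. Poisson summation therefore gives
\[
\tilde P(r)=(\det\mathsf A)^{-1/2}\sum_{n\ll H^{-2}}r_{Q,\xi}(n)\int\phi(s)\beta_n(r-Hs)\,ds .
\]
The integral is $-\frac r{\pi n}\hat\phi(H\sqrt n)\cos(2\pi r\sqrt n)+O(n^{-3/2}+H/n)$. Finally, $\sum_{n\le x}|r_{Q,\xi}(n)|\ll x^{3/2}$.
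\end{proof}

\section{Character sums and periodic approximation}\label{sec:char}

Here we approximate class numbers by periodic functions with small Fourier coefficients. The one arithmetic input is Jutila's mean square estimate \cite{Ju} (see \cite[Theorem 2]{Ar} for a sharper form): for $X,Y\ge1$,
\begin{equation}\label{eq:jutila}
\sum_{|D|\le X}\Big|\sum_{m\le Y}\chi_D(m)\Big|^2\ll X^{1+\eps}Y,
\end{equation}
where $D$ runs over non-square integers congruent to $0$ or $1$ modulo $4$.

\begin{proposition}\label{prop:approx}
Let $\sqrt n\,a(n)$ be one of $N_\pm(n)$, $N_\pm(4n)$, $r_3(n)$. For each $K\ge1$ there is a real sequence
\[
a_K(n)=\sum_{\alpha\in\mathbb Q/\Z,\ \den\alpha\le8K}c_K(\alpha)e(-\alpha n)
\]
such that $a_K(n)\ll K^\eps$, $c_K(\alpha)\ll K^\eps(\den\alpha)^{-3/2}$, and
\begin{equation}\label{eq:l2}
\sum_{n\le N}|a(n)-a_K(n)|^2\ll(NK)^\eps\Big(\frac NK+\sqrt N\Big)\qquad(N\ge1).
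\end{equation}
The term $\sqrt N$ is needed only for $N_+$.
\end{proposition}

\begin{proof}
First take $N_\sigma(n)$ with $\sigma=\pm1$, and ignore the factor $1/\pi$ in \eqref{eq:Lform}. Let $\psi_m(j)$ be the Kronecker symbol $(\sigma j/m)$ if $\sigma j\equiv0,1\pmod4$, and $0$ otherwise. Put
\[
a_K(n)=\sum_{d^2m\le K,\ d^2\mid n}\frac{\psi_m(n/d^2)}{dm}.
\]
Clearly $a_K(n)\ll\log^22K$.

Let $m_0$ be the odd part of $m$. Then $\psi_m(j)$ is the Jacobi symbol $(j/m_0)$ times a bounded function of $j\bmod8$. For $q\mid m_0$, the Fourier coefficients of $(\cdot/m_0)$ at the $\varphi(q)$ fractions with denominator $q$ have equal absolute values. By Parseval's identity, the square of each is at most $\varphi(m_0)/(m_0\varphi(q))\le1/q$. By the Chinese remainder theorem, the Fourier coefficients of $\psi_m$ thus satisfy $\hat\psi_m(\alpha)\ll(\den\alpha)^{-1/2}$. The function $\mathbf 1_{d^2\mid n}\psi_m(n/d^2)$ has period $8d^2m$, and its coefficient at $\alpha$ is $d^{-2}\hat\psi_m(d^2\alpha)\ll d^{-1}(\den\alpha)^{-1/2}$. Hence, with $q=\den\alpha$,
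\[
c_K(\alpha)\ll q^{-1/2}\sum_{d^2m\le K,\ q\mid8d^2m}\frac1{d^2m}\ll K^\eps q^{-3/2}.
\]

Partial summation, Minkowski's inequality and \eqref{eq:jutila} give, for $y>0$,
\[
\sum_{|D|\le X}\Big|\sum_{m>y}\frac{\chi_D(m)}m\Big|^2\ll\frac{X^{1+\eps}}{\max(1,y)}.
\]
If $\sigma n$ is not a square, then $a(n)-a_K(n)=\sum_{d^2\mid n}d^{-1}\sum_{m>K/d^2}\psi_m(n/d^2)/m$. So the $\ell^2$-norm of $a-a_K$ over such $n\le N$ is
\[
\ll N^\eps\sum_{d\le\sqrt N}\frac1d\Big(\frac{N/d^2}{\max(1,K/d^2)}\Big)^{1/2}\ll N^\eps\Big(\frac NK\Big)^{1/2}.
\]
The squares, which occur only for $\sigma=1$, contribute $O(K^\eps\sqrt N)$ to \eqref{eq:l2}.

For $N_\sigma(4n)$ we use $2a_K(4n)$. Its coefficient at $\alpha$ is $2\sum_{4\beta=\alpha}c_K(\beta)$, and each of these four $\beta$ has $\den\beta\ge\den\alpha$. For $r_3$ we use \eqref{eq:r3}.
\end{proof}

We put $c_K(\alpha)=0$ when $\den\alpha>8K$. The next lemma is used only for the third moment.

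\begin{lemma}\label{lem:ident}
For $a(n)=r_3(n)/\sqrt n$ we have $c_K(\alpha)=2\pi\g(\alpha)+O(K^{-1/2+\eps})$, uniformly in $\alpha$.
\end{lemma}

\begin{proof}
Let $q=\den\alpha$. Since $\g(\alpha)\ll q^{-3/2}$, we may assume that $q\le8K$. Sorting lattice points by their classes modulo $q$ gives $\sum_{n\le x}r_3(n)e(\alpha n)=\frac43\pi\g(\alpha)x^{3/2}+O(qx+q^3)$. Hence
\[
\sum_{n\le N}a(n)e(\alpha n)=2\pi\g(\alpha)N+O(K\sqrt N+K^3).
\]
The frequencies of $a_K$ are at distance $\gg K^{-2}$ from each other, so $\sum_{n\le N}a_K(n)e(\alpha n)=c_K(\alpha)N+O(K^3)$. Take $N=K^{10}$, and compare the two sums by Cauchy's inequality and \eqref{eq:l2}.
\end{proof}

\section{Fourth moments of exponential sums}\label{sec:exp}

In this section we prove the estimate on which all our theorems depend.

\begin{proposition}\label{prop:main}
Let $R\ge4$ and $1\le N\le R^3$, and let $v$ be a weight supported in $[\frac12,2]$. Let $a$ be one of the following:
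\begin{enumerate}
\item[(i)] one of the five sequences of Proposition~\ref{prop:approx};
\item[(ii)] one of their approximations $a_{K'}$, with $1\le K'\le R$;
\item[(iii)] the sequence $r_{Q,\xi}(n)/\sqrt n$.
\end{enumerate}
Then, uniformly in $K'$ and $\xi$,
\[
\|Z(\cdot;a,N,v)\|_{4,R}\ll R^\eps\big(1+\sqrt N/R\big)^{1/4}.
\]
\end{proposition}

We treat periodic coefficients in Lemma~\ref{lem:periodic} and coefficients of small mean square in Lemma~\ref{lem:rough}. Two known facts are needed. The first is the theorem of Robert and Sargos \cite[Theorem 2]{RS}: for fixed real $\theta\ne0,1$, a positive integer $M$ and $\delta>0$,
\begin{equation}\label{eq:RS}
\#\{M<m_1,\dots,m_4\le2M:|m_1^\theta+m_2^\theta-m_3^\theta-m_4^\theta|\le\delta M^\theta\}\ll M^\eps(M^2+\delta M^4).
\end{equation}
The second follows by majorizing with a Fej\'er kernel: for real $\omega_j$ and $|c_j|\le1$,
\begin{equation}\label{eq:fejer}
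\frac1X\int_0^{2X}\Big|\sum_jc_je(\omega_jx)\Big|^4dx\ll\#\{(j_1,\dots,j_4):|\omega_{j_1}+\omega_{j_2}-\omega_{j_3}-\omega_{j_4}|\le1/X\}.
\end{equation}

\subsection{Periodic coefficients}
Let $v$ be a weight, let $c$ be a function of period $q$ on $\Z$ with $|c|\le1$, and let $\beta\in\mathbb R$. For $N\ge1$ put
\[
F(t)=\sum_{n\ge1}\frac{v(n/N)}{\sqrt n}e(t\sqrt n)\sum_{k\bmod q}c(k)e\Big(-\Big(\frac kq+\beta\Big)n\Big).
\]

\begin{lemma}\label{lem:B}
If $t\ge1$ and $|\beta|\le t/(8\sqrt N)$, then, writing $\alpha=k/q+\beta$,
\[
F(t)=e(-\tfrac18)\sum_{k\in\Z,\ \alpha>0}c(k)\sqrt{\frac2\alpha}\;v\Big(\frac{t^2}{4\alpha^2N}\Big)e\Big(\frac{t^2}{4\alpha}\Big)+O\big(q(tN)^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
Put $\ell=t/\sqrt N$. Poisson summation and the substitution $n=Nz^2$ give $F(t)=\sum_{k\in\Z}c(k)I(\alpha)$, where
\begin{equation}\label{eq:I}
I(\alpha)=2\sqrt N\int_{1/2}^2v(z^2)\,e\big(N(\ell z-\alpha z^2)\big)\,dz .
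\end{equation}
Suppose that $\ell/5\le\alpha\le2\ell$. The phase is $t^2/(4\alpha)-\alpha N(z-z_0)^2$ with $z_0=\ell/(2\alpha)$, so stationary phase gives
\[
I(\alpha)=e(-\tfrac18)\sqrt{2/\alpha}\;e\big(t^2/(4\alpha)\big)\big(v(z_0^2)+O((N\ell)^{-1})\big).
\]
These $\alpha$ have $1\le k\le3q\ell$, so their total error is $O(q\ell^{-1/2}N^{-1})=O(qt^{-1/2}N^{-3/4})$.

For all other $\alpha$, the derivative of the phase is $\gg N(\ell+|\alpha|)$ in absolute value. Two integrations by parts give $I(\alpha)\ll N^{-3/2}(\ell+|\alpha|)^{-2}$. The sum of these bounds over $k$ is $\ll N^{-3/2}(\ell^{-2}+q/\ell)\ll q/(t\sqrt N)$. No such $\alpha$ occurs in the main term, since $v(z_0^2)\ne0$ forces $\ell/4\le\alpha\le\ell$.
\end{proof}

\begin{lemma}\label{lem:periodic}
Let $R\ge1$, $L=R/\sqrt N$ and $|\beta|\le L/8$. Then
\[
\|F\|_{4,R}\ll(qR)^\eps q^{1/2}\Big(1+\frac{q^2L}N(1+N|\beta|)\Big)^{1/4}+q(RN)^{-1/2}.
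\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:B}. For $R\le t\le2R$ we may restrict the main term to $L/4\le\alpha\le2L$, so that $qL/8\le k\le3qL$. Write $v(y)=\int\check v(s)y^{is}\,ds$, with $\check v$ integrable. By Minkowski's inequality it suffices to consider
\[
L^{-1/2}\sum_kc'(k)e\big(t^2/(4\alpha)\big),\qquad c'(k)\ll1,
\]
with $k$ in one dyadic part of this range. Substitute $x=t^2/4$ and use \eqref{eq:fejer} with $X=R^2$. We have to count quadruples with $|\alpha_1^{-1}+\alpha_2^{-1}-\alpha_3^{-1}-\alpha_4^{-1}|\le R^{-2}$. Now $\alpha^{-1}=q/k+O(|\beta|L^{-2})$ and $R^2=NL^2$, so each quadruple satisfies
\[
|k_1^{-1}+k_2^{-1}-k_3^{-1}-k_4^{-1}|\ll\frac{1+N|\beta|}{NL}\cdot\frac1{qL}.
\]
By \eqref{eq:RS} with $\theta=-1$, there are $\ll(qR)^\eps(qL)^2\big(1+q^2L(1+N|\beta|)/N\big)$ of them. Multiply by $L^{-2}$ and take fourth roots.
\end{proof}

\subsection{Coefficients of small mean square}

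\begin{lemma}\label{lem:rough}
Let $R,N\ge1$, and suppose that $L=R/\sqrt N\le N$. Let $b_n$ be supported on $[N/2,2N]$, with $|b_n|\le1$ and $\sum|b_n|^2\le\nu N$. Then
\[
\Big\|\sum_n\frac{b_n}{\sqrt n}e(t\sqrt n)\Big\|_{4,R}^4\ll N^\eps\Big(1+\frac{\nu^2N}L\Big).
\]
\end{lemma}

\begin{proof}
We may assume that $N\ge4$ and discard the terms with $|b_n|\le1/N$. The others fall into $O(\log N)$ sets $\mathcal A$, on each of which $\lambda/2<|b_n|\le\lambda$ for some $\lambda\le1$. Note that $\lambda^2|\mathcal A|\le4\nu N$. Put
\[
F_{\mathcal A}(t)=\sum_{n\in\mathcal A}\frac{e(t\sqrt n)}{\sqrt n},\qquad\Psi(t)=\max\Big(0,1-\frac{|t|}{4R}\Big),\qquad J=\frac1R\int\Psi|F_{\mathcal A}|^4 .
\]
Since $\hat\Psi\ge0$, expanding the fourth power shows that the terms $n\in\mathcal A$ have fourth moment at most $2\lambda^4J$. It therefore suffices to prove that
\begin{equation}\label{eq:J}
J\ll\frac{|\mathcal A|^2}{NL}+N^\eps .
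\end{equation}

Let $v\ge0$ be a weight equal to $1$ on $[\frac12,2]$, and let $F(t)=\sum_nv(n/N)n^{-1/2}e(t\sqrt n)$. Using $\hat\Psi\ge0$ again, we enlarge two of the four variables:
\[
J\le\frac1R\int\Psi\,|F_{\mathcal A}|^2|F|^2 .
\]
For $|t|\le\sqrt N/2$, write $F(t)=\sum_{k\in\Z}I(k)$ as in \eqref{eq:I}. Two integrations by parts give $I(0)\ll\sqrt N(1+|t|\sqrt N)^{-2}$ and $I(k)\ll N^{-3/2}k^{-2}$ for $k\ne0$. So $F(t)\ll\sqrt N(1+|t|\sqrt N)^{-2}$ in this range. As $F_{\mathcal A}\ll|\mathcal A|/\sqrt N$, the range contributes $O(|\mathcal A|^2/(R\sqrt N))=O(|\mathcal A|^2/(NL))$.

Cut the range $\sqrt N/2\le|t|\le4R$ into dyadic intervals, and note that $F(-t)=\overline{F(t)}$. Lemma~\ref{lem:periodic}, with $q=1$ and $\beta=0$, gives $\|F\|_{4,R_1}\ll N^\eps$ for $\sqrt N/2\le R_1\le4R$, because $R_1/\sqrt N\le4N$. By Cauchy's inequality this range contributes $O(N^\eps J^{1/2})$. Thus $J\ll|\mathcal A|^2/(NL)+N^\eps J^{1/2}$, which implies \eqref{eq:J}.
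\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}
Put $L=R/\sqrt N$. In all cases $a(n)\ll R^\eps$ for $n\le2N$. If $L\ge N$, the claim follows from \eqref{eq:fejer} and \eqref{eq:RS}, with $\theta=\frac12$ and $\delta\asymp1/(NL)$. So let $L<N$, and put
\[
K=\min\big(\sqrt{N/L},\sqrt N\big).
\]
Then
\begin{equation}\label{eq:K}
1\le K\le\sqrt N,\qquad\frac{K^2L}N\le1,\qquad\frac N{K^2L}=\max\Big(1,\frac{\sqrt N}R\Big).
\end{equation}

\emph{Cases (i) and (ii).} In case (i) write $a=a_K+b$. By \eqref{eq:l2}, Lemma~\ref{lem:rough} applies to $R^{-\eps}b(n)v(n/N)$, up to a constant factor, with $\nu\ll1/K$. By \eqref{eq:K} it gives the required bound. In $a_K$ we group the frequencies by their denominator $q$. Lemma~\ref{lem:periodic}, with $\beta=0$, then gives
\[
\|Z(\cdot;a_K,N,v)\|_{4,R}\ll R^\eps\sum_{q\le8K}q^{-3/2}\big(q^{1/2}+q(RN)^{-1/2}\big)\ll R^\eps .
\]
This also proves case (ii) when $K'\le K$. When $K'>K$, the difference $a_{K'}-a_K$ satisfies the same bounds as $b$.

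\emph{Case (iii).} We obtain the decomposition from the circle method. Let
\[
\Theta(\alpha)=\sum_{\mathbf m\in\Z^3}e(\mathbf m\cdot\xi)\,e^{-Q(\mathbf m)/N}e(\alpha Q(\mathbf m)).
\]
Suppose that $\alpha=k/q+\beta$, with $(k,q)=1$, $q\le\sqrt N$ and $|\beta|\le1/(q\sqrt N)$. Put $z=1/N-2\pi i\beta$ and $\gamma_z=e^{-zQ}$. Poisson summation gives
\begin{equation}\label{eq:theta}
\Theta(\alpha)=q^{-3}\sum_{\mathbf l\in\Z^3}G(k,\mathbf l;q)\hat\gamma_z\Big(\frac{\mathbf l}q-\xi\Big),\qquad G(k,\mathbf l;q)=\sum_{\mathbf x\bmod q}e\Big(\frac{kQ(\mathbf x)+\mathbf l\cdot\mathbf x}q\Big).
\end{equation}
We have $G\ll q^{3/2}$ and $\hat\gamma_z(\mathbf y)\ll|z|^{-3/2}\exp(-c|\mathbf y|^2/(N|z|^2))$ for some $c=c(Q)>0$. Since $q|z|\sqrt N\ll1$, it follows, uniformly in $\xi$, that
\begin{equation}\label{eq:weyl}
\sum_{\mathbf l}\Big|\hat\gamma_z\Big(\frac{\mathbf l}q-\xi\Big)\Big|\ll\Big(\frac N{1+N|\beta|}\Big)^{3/2},\qquad\Theta(\alpha)\ll\Big(\frac N{q(1+N|\beta|)}\Big)^{3/2}.
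\end{equation}

Let $\mathfrak M\subset\mathbb R/\Z$ be the union of the disjoint arcs with $q\le K/2$ and $|\beta|\le K/(2qN)$. Write
\[
r_{Q,\xi}(n)e^{-n/N}=a^\sharp(n)+a^\flat(n),\qquad a^\sharp(n)=\int_{\mathfrak M}\Theta(\alpha)e(-\alpha n)\,d\alpha .
\]
Bessel's inequality, Dirichlet's approximation theorem and \eqref{eq:weyl} give
\begin{equation}\label{eq:minor}
\sum_{n\ge1}|a^\flat(n)|^2\ll N^2\Big(\sum_{q>K/2}\frac1{q^2}+\sum_{q\le K/2}\frac1{K^2}\Big)\ll\frac{N^2}K .
\end{equation}

To bound $a^\sharp$ pointwise, put $s(q)=\max_{\mathbf l,n}\big|\sum_{(k,q)=1}e(-kn/q)G(k,\mathbf l;q)\big|$. Then $s(q)\ll q^{5/2}$, and $s(q_1q_2)\le s(q_1)s(q_2)$ for coprime $q_1,q_2$. For a prime $p$ not dividing $2\operatorname{disc}Q$, completing the square turns the sum into $p^{3/2}$ times a unimodular constant times a Sali\'e sum $\sum_k(k/p)e(-(kn+\bar ku)/p)$. So $s(p)\le2p^2$. Write $q=q_1q_2$, where $q_1$ is the product of those $p$ that divide $q$ exactly once. Then $q_2$ is squarefull up to a bounded factor, and
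\[
\sum_{q\le K}\frac{s(q)}{q^3}\ll K^\eps\sum_{q_1\le K}\frac1{q_1}\sum_{q_2\le K}q_2^{-1/2}\ll K^\eps .
\]
By \eqref{eq:theta} and \eqref{eq:weyl} we get $a^\sharp(n)\ll N^{1/2+\eps}$. Hence also $a^\flat(n)\ll N^{1/2+\eps}$ for $n\le2N$.

Now $Z(t;a,N,v)=N^{-1/2}Z(t;a^\sharp+a^\flat,N,v_1)$, where $v_1(y)=y^{-1/2}e^yv(y)$. By \eqref{eq:minor}, Lemma~\ref{lem:rough} handles $N^{-1/2}a^\flat$, with $\nu\ll1/K$. For $a^\sharp$ we apply Lemma~\ref{lem:periodic} for each $q$ and $\beta$; this is allowed because $|\beta|\le1/(2\sqrt N)\le L/8$. By \eqref{eq:K} and \eqref{eq:weyl}, the contribution of $a^\sharp$ is
\[
\ll R^\eps\sum_{q\le K}\int_{\mathbb R}\frac{N\big(q^{1/2}(1+N|\beta|)^{1/4}+q(RN)^{-1/2}\big)}{q^{3/2}(1+N|\beta|)^{3/2}}\,d\beta\ll R^\eps .
\]
This proves the proposition.\qed

\begin{remark}
For $N\asymp R^{2/3}$, the term $q=1$ is the sum $\sum_{n\asymp N}n^{-1/2}e(t\sqrt n)$, and its Poisson dual has the same length. It is the analogue of the main sum for $\zeta(\frac12+it)$. This is why the method stops at the fourth moment.
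\end{remark}

\section{Transfer to the sharp sums}\label{sec:transfer}

We now insert Proposition~\ref{prop:main} into the summation formulas. Throughout this section $\eta>0$ is arbitrarily small, except in the proof of Corollary~\ref{cor:exc}, and $R$ is large.

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Let $\Delta(x)$ be one of $\Delta_1^\pm(x)$, $\Delta_4^\pm(x/4)$, and let $R\le r\le2R$. Insert the partition $w(n/N)$ in Lemma~\ref{lem:shintani}. The blocks with $N>R^{2+\eta}$ contribute $O(1)$, by the decay of $T_\pm$. In the others we use \eqref{eq:T}, whose error term contributes $O(R^\eps)$. This gives
\[
|\Delta(r^2)|\ll R^{1+\eps}+R\sum_{N\le R^{2+\eta}}\int_0^1\big|Z\big(\lambda(r+s/R);a,N,w\big)\big|\,ds ,
\]
where $\lambda\in\{1,\frac12\}$ and $a$ is as in Proposition~\ref{prop:main}(i). By that proposition and Minkowski's inequality, $\|\Delta(r^2)\|_{4,R}\ll R^{1+\eta/8+\eps}$. Therefore each of $\Delta_1^\pm,\Delta_4^\pm$ satisfies
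\begin{equation}\label{eq:Delta}
\int_1^X|\Delta_i^\pm(x)|^4\,dx\ll X^{3+\eps}.
\end{equation}

Sum \eqref{eq:mobius} over $n\le x$. In the main terms, extend the sums over $k\le\sqrt x$ to infinity, which costs $O(\sqrt x)$. The completed sums are the main terms of Section~1.1; see \cite[Proof of Corollary 7.2]{JLSX}. Hence, with the appropriate sign,
\[
|E_j(x)|\ll\sqrt x+\sum_{k\le\sqrt x}\big(|\Delta_1^\pm(x/k^2)|+|\Delta_4^\pm(x/k^2)|\big).
\]
By \eqref{eq:Delta}, the $k$-th term has norm $O(X^{3/4+\eps}/k)$ in $L^4([k^2,X])$. Summing over $k$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
In Lemma~\ref{lem:poisson} take $\phi\ge0$ and $H=R^{-1-\eta}$. The number of lattice points increases with the radius, and the volume changes by $O(R)$ when the radius changes by $O(1/R)$. Also the range $|s|>R^\eta$ contributes $O(1)$ to $\tilde P$. Hence, for $R\le r\le2R$,
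\[
\tilde P(r-1/R)-O(R)\le P_{\mathsf A,\xi}(r)\le\tilde P(r+1/R)+O(R).
\]
Split the sum in Lemma~\ref{lem:poisson} into blocks $N\ll H^{-2}$. The weights $w(y)\hat\phi(H\sqrt{Ny})$ have uniformly bounded derivatives. So Proposition~\ref{prop:main}(iii) gives $\|P_{\mathsf A,\xi}\|_{4,R}\ll R^{1+\eta/4+\eps}$. Sum over dyadic $R$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exc}]
We have $E_j(x)-E_j(N)\ll\sqrt N$ for $N\le x<N+1$, so $\sum_{N\le X}|E_j(N)|^4\ll X^{3+\eps}$. Also, the set of $r\in[R,2R]$ with $|P(r)|>r^{1+\eta}$ has measure $O(R^{1-4\eta+\eps})$. Both claims follow on summing over dyadic ranges.
\end{proof}

\section{The third moment}\label{sec:third}

In this section we prove Theorem~\ref{thm:third}. We first bound the tails of the two series, and then reduce the moment to a cubic expression with coefficients of small period. Its low frequencies are evaluated directly, and the rest after Poisson summation.

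\subsection{The two series}
Write $\alpha_i=k_i/q_i$ in lowest terms, and put
\[
\omega=\alpha_1^{-1}+\alpha_2^{-1}-\alpha_3^{-1}=\frac j{k_1k_2k_3},\qquad j=q_1k_2k_3+q_2k_1k_3-q_3k_1k_2 .
\]
We shall use the identity
\begin{equation}\label{eq:factor}
(q_1k_2+q_2k_1)(q_3k_1-q_1k_3)=q_2q_3k_1^2-q_1j .
\end{equation}

\begin{lemma}\label{lem:tails}
For $V\ge1$ and small $\eps$,
\[
\sum_{\substack{\sqrt{n_1}+\sqrt{n_2}=\sqrt{n_3}\\ n_3\ge V}}(n_1n_2n_3)^{-1/2+\eps}\ll V^{-1/4},\qquad
\sum_{\substack{\omega=0\\ \max_i\max(k_i,q_i)\ge V}}\ \prod_{i=1}^3\frac1{q_i\sqrt{k_i}}\ll V^{-1/5}.
\]
\end{lemma}

\begin{proof}
In the first sum $n_i=dm_i^2$, with $d$ squarefree and $m_1+m_2=m_3$. The sum is thus $\ll\sum_{dm^2\ge V}d^{-3/2+3\eps}m^{-2+6\eps}\ll V^{-1/4}$.

For the second, restrict to dyadic ranges $k_i\asymp B_i$ and $q_i\asymp D_i$, and put $B=\max B_i$, $D=\max D_i$. By \eqref{eq:factor} with $j=0$ and the divisor bound, $q_1,q_2,q_3,k_1$ determine $k_2,k_3$ in $O((BD)^\eps)$ ways. Up to signs the relation $\omega=0$ is symmetric, so we may fix any one $k_i$ instead of $k_1$. The ranges therefore contribute
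\[
\ll(BD)^\eps\min_iB_i\cdot(B_1B_2B_3)^{-1/2}\le(BD)^\eps B^{-1/2}.
\]
Any one $q_i$ is determined by the other five variables, so they also contribute $O(B^{3/2}/D)$. The smaller of these two bounds is $O(\max(B,D)^{-1/4+\eps})$. Now sum over the dyadic ranges.
\end{proof}

Since $r_3(n)\ll n^{1/2+\eps}$ and $\g(\alpha)/\sqrt\alpha\ll q^{-1}k^{-1/2}$, both $\Sigma_1$ and $\Sigma_2$ converge absolutely.

\subsection{Reduction to small periods}
Let $R$ be large, and put
\[
\eta=\tfrac1{150},\qquad K=R^{1/30},\qquad a(n)=r_3(n)/\sqrt n .
\]
Let $N_0$ and $M$ be the least powers of $2$ with $N_0\ge R^{2+4\eta}$ and $M\ge R^{3/5}$. Define
\[
Z(r)=\sum_n\frac{a_K(n)}{\sqrt n}W\Big(\frac n{N_0}\Big)e(r\sqrt n),\qquad
Y(r)=\sum_n\frac{a_K(n)}{\sqrt n}W\Big(\frac nM\Big)e(r\sqrt n).
\]
By Proposition~\ref{prop:main}(ii),
\begin{equation}\label{eq:ZY}
\|Z\|_{4,R}+\|Y\|_{4,R}\ll R^{\eta/2+\eps}.
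\end{equation}
Choose a smooth $\Phi$ supported in $[1,2]$, with $0\le\Phi\le1$, $\Phi=1$ on $[1+R^{-\eta},2-R^{-\eta}]$ and $\Phi^{(l)}\ll_lR^{l\eta}$. Write
\[
\langle F\rangle=R^{-4}\int r^3\Phi(r/R)F(r)\,dr,
\]
so that $\langle1\rangle=\frac{15}4+O(R^{-\eta})$.

\begin{lemma}\label{lem:reduce}
We have $\displaystyle R^{-4}\int_R^{2R}P(r)^3\,dr=-\frac3{4\pi^3}\RE\langle Z^2\bar Z\rangle+O(R^{-\eta/4+\eps})$.
\end{lemma}

\begin{proof}
Put $u(r)=P(r)/r$. Theorem~\ref{thm:sphere} gives $\|u\|_{4,R}\ll R^\eps$. By H\"older's inequality, the left side is $\langle u^3\rangle+O(R^{-\eta/4+\eps})$. We use twice the inequality
\begin{equation}\label{eq:holder}
\langle F^3-G^3\rangle\ll\|F-G\|_{2,R}\big(\|F\|_{4,R}+\|G\|_{4,R}\big)^2 .
\end{equation}

In Lemma~\ref{lem:poisson} take $\hat\phi(y)=W(y^2)$ and $H=N_0^{-1/2}$, and put $\tilde u(r)=\tilde P(r)/r$. For $|y|\le1/R$ and $R\le r\le2R$, we have $P(r)-P(r-y)\ll R^{1+\eps}$. This improves to $O(R^2|y|)$ unless $r$ lies within $|y|$ of some $\sqrt n$, and such $r$ form a set of measure $O(R^2|y|)$. Put $y=Hs$ and integrate against $\phi(s)$; the range $|s|>R^\eps$ is negligible. We find that $u-\tilde u\ll R^\eps$ and $\|u-\tilde u\|_{2,R}\ll R^{-\eta+\eps}$. By \eqref{eq:holder}, $\langle u^3-\tilde u^3\rangle\ll R^{-\eta+\eps}$.

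Next, by Lemma~\ref{lem:poisson},
\[
\tilde u+\frac1\pi\RE Z=\frac1\pi\RE\sum_{N\le N_0}Z(r;a_K-a,N,w)+O\Big(\frac{\log R}R\Big).
\]
The frequencies in the block $N$ are at distance $\gg N^{-1/2}$ from each other. By the mean value theorem for exponential sums and \eqref{eq:l2}, the block has mean square $\ll R^\eps(1+\sqrt N/R)/K\ll R^{2\eta+\eps}/K$. So \eqref{eq:holder} and \eqref{eq:ZY} allow us to replace $\tilde u$ by $-\pi^{-1}\RE Z$, with an error $O(R^{2\eta+\eps}K^{-1/2})=O(R^{-1/300+\eps})$.

Finally, $(\RE Z)^3=\frac14\RE Z^3+\frac34\RE Z^2\bar Z$. All frequencies of $Z^3$ are at least $3$, so $\langle Z^3\rangle\ll R^{-1}$ by repeated integration by parts.
\end{proof}

\subsection{Low frequencies}

\begin{lemma}\label{lem:low}
We have $\langle Y^2\bar Y\rangle=\frac{15}4\Sigma_1+O(R^{-\eta/4+\eps})$.
\end{lemma}

\begin{proof}
Let $n_i\le2M$, and suppose that $\sqrt{n_1}+\sqrt{n_2}-\sqrt{n_3}\ne0$. The product of the four numbers $\sqrt{n_1}\pm\sqrt{n_2}\pm\sqrt{n_3}$ is an integer. If it is nonzero, then $|\sqrt{n_1}+\sqrt{n_2}-\sqrt{n_3}|\gg M^{-3/2}\gg R^{-9/10}$. If it is zero, then $\sqrt{n_1}+\sqrt{n_2}-\sqrt{n_3}$ equals $2\sqrt{n_1}$ or $2\sqrt{n_2}$. In both cases the term is negligible, by integration by parts.

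Among the exact relations, those with $n_3>R^\eta$ contribute $O(R^{-\eta/4+\eps})$, both here and in $\Sigma_1$, by Lemma~\ref{lem:tails}. In the others $W(n_i/M)=1$, and $a_K(n_i)-a(n_i)\ll R^{\eta/2+\eps}K^{-1/2}$ by \eqref{eq:l2}. This error is smaller than $R^{-\eta/4}$.
\end{proof}

\subsection{High frequencies}

\begin{lemma}\label{lem:high}
We have $\langle Z^2\bar Z-Y^2\bar Y\rangle=\frac{15}4(2\pi)^32^{3/2}e(-\frac18)\Sigma_2+O(R^{-\eta/5+\eps})$.
\end{lemma}

\begin{proof}
Put $U_N(y)=W(y/N)-W(2y)$. Apply Lemma~\ref{lem:B}, with $\beta=0$, to each dyadic block of $Z$ and each denominator $q\le8K$. The errors add up to $O(K^{1/2}R^{-1/2+\eps})$, so
\[
Z(r)=e(-\tfrac18)\sum_{\alpha\in\mathbb Q,\ \alpha>0}c_K(\alpha)\sqrt{\frac2\alpha}\;U_{N_0}\Big(\frac{r^2}{4\alpha^2}\Big)e\Big(\frac{r^2}{4\alpha}\Big)+O(R^{-1/3}).
\]
The same holds for $Y$, with $U_M$. By \eqref{eq:ZY}, the quantity in the lemma equals, up to $O(R^{-1/4})$,
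\begin{equation}\label{eq:triple}
2^{3/2}e(-\tfrac18)\sum_{\alpha_1,\alpha_2,\alpha_3}\frac{c_K(\alpha_1)c_K(\alpha_2)\overline{c_K(\alpha_3)}}{\sqrt{\alpha_1\alpha_2\alpha_3}}\,\big\langle\Omega(r)\,e(r^2\omega/4)\big\rangle,
\end{equation}
where $\Omega=\prod_iU_{N_0}(y_i)-\prod_iU_M(y_i)$ and $y_i=r^2/(4\alpha_i^2)$. The coefficient is $O(R^\eps\prod_iq_i^{-1}k_i^{-1/2})$.

If $\Omega\ne0$, then $\frac12<y_i<2N_0$ for all $i$, and $y_i>M$ for some $i$. So all $\alpha_i\ll R$, and $\min_i\alpha_i\ll R^{7/10}$. Since $\Omega^{(l)}\ll_lR^{-l}$, integration by parts shows that the terms with $|\omega|>R^{-2+2\eta}$ are negligible. In the other terms $|\omega|<\alpha_i^{-1}$ for all $i$. By symmetry we may assume that $\alpha_1\le\alpha_2$, and then $\alpha_3<\alpha_1\le3\alpha_3$. Consequently
\begin{equation}\label{eq:sizes}
k_1,k_3\ll KR^{7/10},\qquad k_2\ll KR .
\end{equation}

Consider the terms with $\omega\ne0$ and $k_i\asymp B_i$. There are $O(B_1B_2B_3R^{-2+2\eta})$ possible values of the nonzero integer $j$. The left side of \eqref{eq:factor} is positive, because $\alpha_3<\alpha_1$. Hence $q_1,q_2,q_3,k_1,j$ determine $k_2,k_3$ in $O(R^\eps)$ ways. After summing over the $q_i$ with weights $1/q_i$, and using \eqref{eq:sizes}, these terms contribute
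\[
\ll R^{-2+2\eta+\eps}B_1^{3/2}B_2^{1/2}B_3^{1/2}\ll K^{5/2}R^{-1/10+2\eta+\eps}=R^{-1/300+\eps}.
\]

It remains to treat $\omega=0$. By Lemma~\ref{lem:tails}, the terms with some $k_i$ or $q_i$ larger than $R^\eta$ contribute $O(R^{-\eta/5+\eps})$, both to \eqref{eq:triple} and to $\Sigma_2$. In the others $2M\le y_i\le N_0$, so $\Omega=1$. For these, Lemma~\ref{lem:ident} gives
\[
c_K(\alpha_i)=2\pi\g(\alpha_i)+O\big(R^{3\eta/2+\eps}K^{-1/2}q_i^{-3/2}\big),
\]
and by Lemma~\ref{lem:tails} the resulting error is $O(R^{3\eta/2+\eps}K^{-1/2})=O(R^{-\eta+\eps})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:third}]
Lemmas~\ref{lem:reduce}, \ref{lem:low} and~\ref{lem:high} give
\[
\int_R^{2R}P(r)^3\,dr=-15\Big(\frac3{16\pi^3}\Sigma_1+3\sqrt2\,\RE\big(e(-\tfrac18)\Sigma_2\big)\Big)R^4+O\big(R^{4-1/750+\eps}\big).
\]
Replace $R$ by $R/2,R/4,\dots$ and add.
\end{proof}

\begin{thebibliography}{99}
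\bibitem{Ar} M. V. Armon, \emph{Averages of real character sums}, J. Number Theory 77 (1999), 209--226.
\bibitem{BK} C. Bellotti and B. Kerr, \emph{On the Gauss sphere problem}, arXiv:2610.29636.
\bibitem{CI1} F. Chamizo and H. Iwaniec, \emph{On the sphere problem}, Rev. Mat. Iberoamericana 11 (1995), 417--429.
\bibitem{CI2} F. Chamizo and H. Iwaniec, \emph{On the Gauss mean-value formula for class number}, Nagoya Math. J. 151 (1998), 199--208.
\bibitem{CU} F. Chamizo and A. Ubis, \emph{An average formula for the class number}, Acta Arith. 122 (2006), 75--90.
\bibitem{CGG} L. Colzani, B. Gariboldi and G. Gigante, \emph{Mixed $L^p(L^2)$ norms of the lattice point discrepancy}, arXiv:1706.04419.
\bibitem{Ga} C. F. Gauss, \emph{Disquisitiones Arithmeticae}, Leipzig, 1801.
\bibitem{HB79} D. R. Heath-Brown, \emph{A large values estimate for Dirichlet polynomials}, J. London Math. Soc. (2) 20 (1979), 8--18.
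\bibitem{HB92} D. R. Heath-Brown, \emph{The distribution and moments of the error term in the Dirichlet divisor problem}, Acta Arith. 60 (1992), 389--415.
\bibitem{HB99} D. R. Heath-Brown, \emph{Lattice points in the sphere}, Number Theory in Progress, Vol.~2, de Gruyter, 1999, 883--892.
\bibitem{HKLW} T. A. Hulse, C. I. Kuan, D. Lowry-Duda and A. Walker, \emph{Second moments in the generalized Gauss circle problem}, Forum Math. Sigma 6 (2018), e24.
\bibitem{IS} A. Ivi\'c and P. Sargos, \emph{On the higher moments of the error term in the divisor problem}, Illinois J. Math. 51 (2007), 353--377.
\bibitem{Ja} V. Jarn\'ik, \emph{\"Uber die Mittelwerts\"atze der Gitterpunktlehre V}, \v Casopis P\v est. Mat. Fys. 69 (1940), 148--174.
\bibitem{JLSX} B. Jia, C. Luo, X. Song and W. Xiong, \emph{On the error term in Gauss's mean value formulas for class numbers}, arXiv:2611.10606.
\bibitem{Ju} M. Jutila, \emph{On character sums and class numbers}, J. Number Theory 5 (1973), 203--214.
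\bibitem{La} Y.-K. Lau, \emph{On the mean square formula of the error term for a class of arithmetical functions}, Monatsh. Math. 128 (1999), 111--129.
\bibitem{Liu} B. Liu, \emph{On a complete written proof of the Generalized Riemann Hypothesis for Dirichlet $L$-functions}, arXiv:2611.38136.
\bibitem{Mo} H. L. Montgomery, \emph{Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis}, Amer. Math. Soc., 1994.
\bibitem{RS} O. Robert and P. Sargos, \emph{Three-dimensional exponential sums with monomials}, J. Reine Angew. Math. 591 (2006), 1--20.
\bibitem{Sh} T. Shintani, \emph{On zeta-functions associated with the vector space of quadratic forms}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 22 (1975), 25--65.
\bibitem{Si} C. L. Siegel, \emph{The average measure of quadratic forms with given determinant and signature}, Ann. of Math. (2) 45 (1944), 667--685.
\bibitem{Ts} K.-M. Tsang, \emph{Higher-power moments of $\Delta(x)$, $E(t)$ and $P(x)$}, Proc. London Math. Soc. (3) 65 (1992), 65--84.
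\end{thebibliography}

\end{document}
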